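\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A_m}
\newcommand{\B}{\mathcal B_m}
\newcommand{\I}{\mathcal I}
\newcommand{\dir}[1]{[\![#1]\!]}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\He}{He}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

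\title[Subpolynomial distortion and partial transportation]{Subpolynomial distortion for unordered $m$-tuples with a partial transportation metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a non-empty proper open set $\Omega\subset\R^n$, consider the unordered tuples of at most $m$ points of $\Omega$ with the partial transportation metric $Wb_2$ of Figalli and Gigli. Bate and Garc\'ia Pulido embedded this space into Hilbert space with distortion $O_n(m^{n+5/2})$.

We construct an embedding with distortion $m^{o(1)}$, uniformly in $n$ and $\Omega$. The same bound holds for Almgren's space of unordered $m$-tuples with the Wasserstein distance $W_2$. It follows that, for $1\le p<\infty$, the least distortion for $Wb_p$ is $m^{|1/p-1/2|+o(1)}$.
\end{abstract}

\maketitle

\section{Introduction}

Unordered tuples of points occur as the values of multiple valued functions, as point clouds and as persistence barcodes. In each case they are compared by optimal transport. Write $\dir x$ for the unit mass at $x$. For a metric space $(Y,d)$, let $\A(Y)$ be the set of measures $\sum_{i=1}^m\dir{x_i}$ on $Y$, with the Wasserstein distance
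\[
W_2\Big(\sum_i\dir{x_i},\sum_i\dir{x_i'}\Big)=\min_\sigma\Big(\sum_i d(x_i,x'_{\sigma(i)})^2\Big)^{1/2},
\]
where $\sigma$ ranges over permutations.

Tuples of different sizes can be compared using the metric of Figalli and Gigli \cite{FG}. Let $\Omega$ be a non-empty proper open subset of $\R^n$ and $1\le p<\infty$. Then $Wb_p(\mu,\nu)^p$ is the infimum of $\int\|x-y\|^p\,d\gamma$ over all measures $\gamma$ on $\overline\Omega\times\overline\Omega$ whose marginals agree with $\mu$ and $\nu$ inside $\Omega$. We write $\B(\Omega)$ for the set of sums of at most $m$ unit masses in $\Omega$.

Almgren \cite{Alm,DLS} found a bi-Lipschitz embedding of $\A(\R^n)$ into a Euclidean space by sorting the projections of a tuple onto finitely many lines. Bate and Garc\'ia Pulido \cite{BGP} combined it with a Whitney decomposition to embed $(\B(\Omega),Wb_2)$ into Hilbert space. The \emph{distortion} $\operatorname{Lip}(f)\operatorname{Lip}(f^{-1})$ of their embedding is $O_n(m^{n+5/2})$. Dym, Wellershoff, Tsoukanis, Levy and Balan \cite{DWTLB} have since shown that sorting embeds $\A(\R^n)$ with distortion $O(m^2)$ for every $n$; see \cite{CCO} for the plane and \cite{And} for further results on the dependence on $n$. Inserted into the argument of \cite{BGP}, this gives $O_n(m^{7/2})$ for $\B(\Omega)$. It is also shown in \cite{DWTLB} that, for $n\ge2$, sorting projections cannot achieve a distortion of smaller order than $\sqrt m$. All previous upper bounds that we know of for $n\ge 2$ grow at least like a power of $m$.

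We prove that no power of $m$ is needed.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for all $m\ge3$, $n\ge1$ and non-empty proper open $\Omega\subset\R^n$, the space $(\B(\Omega),Wb_2)$ embeds into Hilbert space with distortion at most
\[
\exp\big(C(\log m)^{3/4}(\log\log m)^{1/4}\big).
\]
The same is true of $(\A(\ell_2),W_2)$.
\end{theorem}

This determines the optimal power of $m$ for each of the metrics $Wb_p$.

\begin{corollary}\label{allp}
For $1\le p<\infty$, the least distortion of an embedding of $(\B(\Omega),Wb_p)$ into Hilbert space is $m^{|1/p-1/2|+o(1)}$, uniformly in $p$, $n$ and $\Omega$.
\end{corollary}

The proof of Theorem \ref{main} begins with two reductions. In Section \ref{sec-short} we remove the boundary and lower the dimension. In Section \ref{sec-cubes} we reduce to separating tuples that are far apart and lie in a cube of side polynomial in $m$.

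For $W_1$ and target $L_1$, one could now integrate against a fixed multiscale family of test functions \cite{Cha,IT}. However, near a measure $\mu$, the distance $W_2$ resembles a negative Sobolev norm weighted by $\mu$ (see \cite{Pey}), and so we let the test functions depend on $\mu$. In Section \ref{sec-coord} we use a convex minimisation problem to attach to $\mu$ a short decreasing sequence of conformal metrics, and construct a family of test functions from each. The test functions of one stage are linear combinations of those of earlier stages, with coefficients that vary slowly with $\mu$. Those of stage zero do not depend on $\mu$. In Section \ref{sec-hilbert} we encode these linear relations in nested coherent states. The phases of their inner products then approximate the integrals of the adapted test functions against $\mu-\nu$.

Several ingredients come from elsewhere. The cut-off in Section \ref{sec-cubes} is modelled on that of \cite{BGP}, and the summation over scales uses the growth of balls, as in \cite{KLMN}. Lengthening a metric in response to exponentially decaying weights is an idea from length-constrained expander decompositions \cite{HRG}. Strongly convex regularisation is used to obtain Lipschitz dependence on the data in \cite{KY,LVYZ}, and the shifted entropy that we use appears in \cite{BCN}.

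Persistence barcodes with at most $m$ bars form the space $\B(\{(x,y)\in\R^2:y>x\})$, see \cite{DL}. Corollary \ref{allp} therefore gives the optimal exponent for embedding barcodes into Hilbert space. We do not determine the $m^{o(1)}$ factor, which is known to be unbounded when $p=2$ and $n\ge3$; see Remark \ref{final}.

\section{Wasserstein distance and coherent states}

We write $\|\cdot\|$ for Hilbert norms and $|\cdot|$ for the supremum norm on a Euclidean space. The letter $C$ denotes absolute constants that may change from line to line.

If two tuples in $\ell_2$ are padded with the same number of copies of $\dir0$, their distance does not increase, and decreases by a factor of at most $\sqrt2$. Indeed, the points matched with the padding can be paired with each other, and $\|x-y\|^2\le2\|x\|^2+2\|y\|^2$. We may therefore assume throughout that $m$ exceeds a large absolute constant.

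\begin{notation}
Set
\[
\Lambda=e^{\sqrt{\log m\log\log m}},\qquad h=\big\lceil\sqrt{\log m/\log\log m}\,\big\rceil,\qquad k=\lceil\sqrt h\,\rceil,\qquad D=\Lambda^k.
\]
We write $A\lesssim B$ if $A\le\Lambda^CB$. Thus $m^{1/h}\lesssim1$, $(C\log m)^{Ch}\lesssim1$ and $m^{1/k}\le D$. Theorem \ref{main} asserts a distortion bound of $D^C$. We only chain boundedly many inequalities $\lesssim$, and track the loss explicitly in inductions.
\end{notation}

\begin{definition}
Let $Y$ be a convex subset of a Euclidean space. A \emph{motion} is a curve $\mu_\tau=\sum_i\dir{x_i+\tau v_i}$ in $\A(Y)$ with $\sum_i\|v_i\|^2=1$. A dot denotes the derivative along a motion, and statements about such derivatives are made for almost every $\tau$.
\end{definition}

Any $\mu\ne\nu$ are joined by a motion of duration $W_2(\mu,\nu)$. Hence, to bound the Lipschitz constant of a locally Lipschitz map on $\A(Y)$, it suffices to bound its speed along motions.

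For vectors with non-negative entries, let $\He(p,p')=\sum_j(\sqrt{p_j}-\sqrt{p_j'})^2$ be the squared Hellinger distance. It is positively homogeneous and subadditive in the pair $(p,p')$, and so does not increase when coordinates are merged by addition.

For $a\in2^\Z$, let $\omega_a(p)=\sqrt a\cos(\frac\pi2\log_2(p/a))$ if $a/2<p<2a$, and $\omega_a(p)=0$ otherwise. For $p,p'>0$,
\begin{equation}\label{omega}
\sum_a\frac{\omega_a(p)^2}a=1,\qquad\sum_a(\omega_a(p)-\omega_a(p'))^2\le C(\sqrt p-\sqrt{p'})^2.
\end{equation}

Inner products are linear in the first variable. The \emph{coherent state} of a vector $u$ in a complex Hilbert space is the unit vector $\Coh(u)=e^{-\|u\|^2/2}\bigoplus_{l\ge0}u^{\otimes l}/\sqrt{l!}$, see \cite{Gui}. The map $\Coh$ is Lipschitz on bounded sets and
\begin{equation}\label{coh}
\langle\Coh(u),\Coh(u')\rangle=\exp\big(-\tfrac12\|u-u'\|^2+\mathrm i\im\langle u,u'\rangle\big).
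\end{equation}
Finally, for unit vectors $U,U'$ and $\beta,\beta'\ge0$, the triangle inequality gives
\begin{equation}\label{unit}
\|\beta U-\beta'U'\|\ge\tfrac\beta2\|U-U'\|\ge\tfrac\beta2|1-\langle U,U'\rangle|.
\end{equation}

\section{The shortcut metric and reduction of the dimension}\label{sec-short}

Let $\Omega^*=\Omega\cup\{\partial\}$ and $\varrho(x)=\dist(x,\partial\Omega)$. The \emph{shortcut metric} on $\Omega^*$ is given by
\[
\delta(x,y)=\min\{\|x-y\|,\varrho(x)+\varrho(y)\},\qquad\delta(x,\partial)=\varrho(x).
\]
We use the following result, which is \cite[Lemma 3.3]{BGP} with all masses multiplied by $m$. Here $W_p$ is defined as $W_2$ is, with $p$-th powers in place of squares.

\begin{lemma}[Bate and Garc\'ia Pulido]\label{bgp}
For $1\le p<\infty$, the map $\mu\mapsto\mu+(2m-\mu(\Omega))\dir\partial$ embeds $(\B(\Omega),Wb_p)$ isometrically into $(\mathcal A_{2m}(\Omega^*),W_p)$.
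\end{lemma}

The next lemma shows that the boundary costs only a constant factor.

\begin{lemma}\label{short}
$\Omega^*$ embeds into $\ell_2$ with distortion at most $C$.
\end{lemma}

\begin{proof}
Let $f(\partial)=0$ and $f(x)=\big(\omega_a(\varrho(x)^2)\Coh(x/\sqrt a)\big)_{a\in2^\Z}$. By \eqref{omega}, $\|f(x)\|$ is comparable to $\varrho(x)$. By \eqref{coh}, $\|\Coh(x/\sqrt a)-\Coh(y/\sqrt a)\|$ is comparable to $\min\{1,\|x-y\|/\sqrt a\}$. With \eqref{omega} this gives $\|f(x)-f(y)\|\le C\|x-y\|$, and so $f$ is $C$-Lipschitz for $\delta$.

Suppose that $\varrho(x)\ge\varrho(y)$ and choose $a$ with $\omega_a(\varrho(x)^2)^2\ge a/2$. Applying \eqref{unit} to this coordinate gives $C\|f(x)-f(y)\|\ge\min\{2\varrho(x),\|x-y\|\}\ge\delta(x,y)$.
\end{proof}

We lower the dimension by a standard random projection. Compare \cite{And}, where projecting to dimension $8m$ is shown to cost a constant factor.

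\begin{lemma}\label{proj}
If $\A(\R^k)$ embeds into Hilbert space with distortion $A$, then $\A(\ell_2)$ does so with distortion at most $Cm^{2/k}A$.
\end{lemma}

\begin{proof}
For $v\in\ell_2$ let $\Gamma v=k^{-1/2}\sum_lv_lg_l$, with $g_l$ independent standard Gaussian vectors in $\R^k$. Then $\mathbb E\|\Gamma v\|^2=\|v\|^2$ and $\mathbb P(\|\Gamma v\|<\alpha\|v\|)\le(\alpha\sqrt e)^k$. Take $\alpha=m^{-2/k}/4$. With probability at least $1/2$, we have $\|\Gamma v\|\ge\alpha\|v\|$ for all $m^2$ differences $v$ of a point of $\mu$ and a point of $\nu$. Therefore
\[
\tfrac12\alpha^2W_2(\mu,\nu)^2\le\mathbb E\,W_2(\Gamma_\#\mu,\Gamma_\#\nu)^2\le W_2(\mu,\nu)^2.
\]
Applying the given embedding to $\Gamma_\#\mu$ yields the required map into a Hilbert space valued $L^2$.
\end{proof}

\section{A description of \texorpdfstring{$\A(\R^k)$}{Am(Rk)} in terms of tuples in a cube}\label{sec-cubes}

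A tuple can have structure at as many as $m$ different scales, so that adding up one map for each scale would lose a power of $m$. To avoid this, we record positions relative to a local centre and discard the points that are very close to it.

A \emph{cell} is a pair $Q=(r,y)$ with $r\in2^\Z$ and $y\in r\Z^k$. Set
\[
\chi_Q(x)=\min\{1,(3-|x-y|/r)_+\},\qquad w_Q(x)=e^{-|x-y|/r}.
\]
The \emph{interquartile mean} of a probability measure on $\R$ is the average of its quantile function over $[1/4,3/4]$. It is $2$-Lipschitz for $W_1$.

\begin{definition}
For $\mu=\sum_i\dir{x_i}$ let $M_Q=\sum_iw_Q(x_i)$. Let $b_Q\in\R^k$ be the coordinatewise interquartile mean of $w_Q\mu/M_Q$. Obtain $z_i$ from $x_i-b_Q$ by moving each coordinate a distance $m^{-8}r$ towards $0$, stopping if it reaches $0$. Define
\[
\Phi_Q(\mu)=\sum_i\dir{(\chi_Q(x_i)z_i,\ \chi_Q(x_i)^2z_i)}\in\A(\R^{2k}).
\]
\end{definition}

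Call $Q$ \emph{occupied} if $|x_i-y|\le3r$ for some $i$. In this case $M_Q\ge e^{-3}$, and so less than a quarter of the weight lies outside the cube $\{|x-y|\le(\log m+5)r\}$. Thus $b_Q$ belongs to this cube, and is unchanged if the weighted measure is retracted onto it coordinatewise. Since the logarithmic derivative of $w_Q(x_i)$ has absolute value at most $|v_i|/r$, it follows that
\begin{equation}\label{centre}
|\dot b_Q|\le C\log m\sum_i\frac{w_Q(x_i)}{M_Q}|v_i|\qquad\text{for occupied }Q.
\end{equation}
It also follows that $\Phi_Q(\mu)\in\A([-mr,mr]^{2k})$ for every $Q$.

\begin{lemma}\label{glue-up}
For all $\mu,\nu\in\A(\R^k)$, we have $\sum_QW_2(\Phi_Q\mu,\Phi_Q\nu)^2\lesssim W_2(\mu,\nu)^2$.
\end{lemma}

\begin{proof}
Call $i$ \emph{active} for $Q$ if $|x_i-y|\le3r$ and $|x_i-b_Q|\ge m^{-8}r$. Let $A_Q\le e^3M_Q$ be the number of active indices. Along a motion, the $i$-th point of $\Phi_Q(\mu)$ has speed $\lesssim|v_i|+|\dot b_Q|$ if $i$ is active, and speed zero otherwise. By \eqref{centre}, the sum of the squared speeds is
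\[
\lesssim\sum_l\alpha_{Q,l}|v_l|^2,\qquad\text{where }\alpha_{Q,l}=\mathbf 1_{\{l\text{ active}\}}+A_Qw_Q(x_l)/M_Q.
\]
It suffices to show that $\sum_Q\alpha_{Q,l}\lesssim1$ for each $l$. Note that $\alpha_{Q,l}\le2e^3w_Q(x_l)$, and that $\alpha_{Q,l}=0$ unless $Q$ is occupied.

First consider the cells with $|y-x_l|>2r\log m$. A point $x_i$ occupies at most $7^k$ of them for each $r$. For these, $w_Q(x_l)\le e^{3-|x_i-x_l|/r}$ and $|x_i-x_l|/r\ge2\log m-3$. Summing over $r$ and $i$, such cells contribute at most $C7^k/m$.

There are $\lesssim1$ remaining cells for each $r$, and they satisfy $w:=w_Q(x_l)\ge m^{-2}$. Let $n_-$ be the number of points with $|x_i-x_l|\le m^{-8}r/3$, which we call the \emph{core}, and let $n_+$ be the number with $|x_i-x_l|\le mr$. Set $g_r=\min\{1,n_+/n_--1\}$. As $g_r\le2\log(n_+/n_-)$, telescoping gives $\sum_rg_r\le C(\log m)^2$.

It remains to show that $\alpha_{Q,l}\le Cg_r$. This is clear if $g_r>w/10$. Otherwise, the core has weight at least $wn_-/2$, while the other points have weight at most $g_rn_-+me^{-m/2}\le wn_-/8$. Hence $|b_Q-x_l|\le m^{-8}r/3$, and no point of the core is active. Thus $A_Q\le g_rn_-$ and $\alpha_{Q,l}\le2g_r$.
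\end{proof}

The maps $\Phi_Q$ may fail to see the translation of a cluster. This information is recovered by Almgren's sorting map. Let $\Sigma\mu$ be the function sending $u\in\R^k$ to the non-decreasing rearrangement of $(\langle u,x_i\rangle)_i$. Then $\Sigma$ is a $1$-Lipschitz map into $\R^m$-valued $L^2$ of the standard Gaussian measure.

\begin{lemma}\label{glue-low}
Let $\Delta=W_2(\mu,\nu)>0$. There is a set $\mathcal S$ of at most $m$ cells, each with $r\le2m^6\Delta$, such that
\[
\Delta^2\le C\|\Sigma\mu-\Sigma\nu\|^2+C\sum_{Q\in\mathcal S}W_2(\Phi_Q\mu,\Phi_Q\nu)^2.
\]
\end{lemma}

\begin{proof}
Label $\mu=\sum\dir{x_i}$ and $\nu=\sum\dir{x_i'}$ according to an optimal matching. Join $i$ and $l$ if $\|x_i-x_l\|\le m^4\Delta$, and call the components of this graph \emph{clusters}. For a cluster $S$, let $\mu_S,\nu_S$ be the corresponding subtuples and let $a_S$ be the mean of $x_i-x_i'$ over $S$.

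For a standard Gaussian $u$, with probability at least $1-C\sqrt k/m^2\ge11/12$ we have $|\langle u,x_i-x_l\rangle|>2\|u\|\Delta$ for all $i,l$ in different clusters. On this event, each cluster occupies the same positions in $\Sigma\mu(u)$ as in $\Sigma\nu(u)$, so that $\|\Sigma\mu(u)-\Sigma\nu(u)\|^2\ge\sum_S\#S\,\langle u,a_S\rangle^2$. Since $\mathbb E\langle u,a\rangle^4=3\|a\|^4$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{means}
\sum_S\#S\,\|a_S\|^2\le2\|\Sigma\mu-\Sigma\nu\|^2.
\end{equation}

Choose $r\in2^\Z$ with $m^6\Delta\le r<2m^6\Delta$. Assign to each cluster $S$ a cell $Q=(r,y)$ such that $\chi_Q=1$ at all points of $\mu_S$ and $\nu_S$, and let $\mathcal S$ be the set of assigned cells. Fix $Q\in\mathcal S$ and write $b=b_Q(\mu)$, $b'=b_Q(\nu)$. The cell is occupied throughout the motion from $\mu$ to $\nu$, so $\|b-b'\|\le m\Delta$ by \eqref{centre}. Let $\delta_Q$ be the distance between the tuples defined as $\Phi_Q\mu$ and $\Phi_Q\nu$ are, but without moving any coordinates towards $0$. Using Lemma \ref{glue-up},
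\begin{equation}\label{deltaQ}
\delta_Q\le W_2(\Phi_Q\mu,\Phi_Q\nu)+\Delta/m\le m\Delta.
\end{equation}

Let $S$ be assigned to $Q$, and suppose that an optimal matching for $\delta_Q$ pairs $i\in S$ with $l$, at distance $e$. With $z=x_i-b$, $z'=x_l'-b'$ and $\chi=\chi_Q(x_l')$, we have
\[
\|z-\chi z'\|\le e,\qquad\chi(1-\chi)\|z'\|\le2e.
\]
If $l\in S$ then $\|z-z'\|\le e$. Suppose $l\notin S$. If $\chi\ge1/2$ then $\|z-z'\|\le5e$, whence $\|x_i-x_l\|\le7m\Delta$, a contradiction. So $\chi<1/2$ and $\|z\|\le5e$. The same holds with $\mu$ and $\nu$ exchanged. Keep the pairs that lie inside $S$ and match the remaining points of $\mu_S$ and $\nu_S$ arbitrarily. This shows that the translated subtuples satisfy
\[
\sum_{S\text{ assigned to }Q}W_2(\mu_S-b,\nu_S-b')^2\le100\,\delta_Q^2.
\]
Splitting the displacements of a matching into their mean and the remainder gives
\[
W_2(\mu_S,\nu_S)^2\le W_2(\mu_S-b,\nu_S-b')^2+\#S\,\|a_S\|^2.
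\]
Now sum over $S$ and apply \eqref{means} and \eqref{deltaQ}. The error term is at most $200\Delta^2/m$ and can be absorbed.
\end{proof}

\section{Coordinates adapted to a tuple}\label{sec-coord}

The set $\Omega$ plays no further role in the construction, and we now write $n=2k$. Let $N\in[m^{12},2m^{12})$ be a power of two, and set
\[
Y=[0,N]^n,\qquad X=Y\cap N^{-1}\Z^n,\qquad K=4N^{3/k}\le D^C.
\]
All tuples in this section belong to $\A(Y)$. We identify measures on $X$ with non-negative vectors, and write $\lip\phi(x)$ for the pointwise Lipschitz constant of $\phi$ at $x$.

\subsection{A family of conformal metrics}

Let $\mathcal Q$ consist of the cells $Q=(r,y)=(r_Q,y_Q)$ with $r\in2^\Z\cap[1/N,N]$ and $y\in Y\cap r\Z^n$. Set
\[
\eta_Q(x)=\prod_{a=1}^n(1-|x_a-y_a|/r)_+,\qquad X_Q=\{w\in Y\cap r\Z^n:|w-y|\le2r\}.
\]
For $\phi\colon X\to\R$, let $\Pi_r\phi=\sum_{r_Q=r}\phi(y_Q)\eta_Q$ be its multilinear interpolant on $Y$, and set $\Pi_{2N}\phi=\phi(0)$. As in the Faber--Schauder expansion,
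\[
\Pi_r\phi-\Pi_{2r}\phi=\sum_{r_Q=r}\lambda_Q(\phi)\eta_Q,\qquad\lambda_Q(\phi):=\phi(y)-\Pi_{2r}\phi(y)=\sum_we_Q(w)(\phi(y)-\phi(w)),
\]
where $e_Q$ is a probability vector on $X_Q$.

Let $\upsilon$ be the uniform measure on $Y$ of mass $N^{-2}$, and define
\[
c_Q=c_Q(\mu)=\int(4r-|x-y|)_+^2\,d(\mu+\upsilon)(x).
\]
Each point contributes to at most $9^n$ cells of each size. Consequently
\begin{equation}\label{c}
\He(c(\mu),c(\nu))\lesssim W_2(\mu,\nu)^2,\qquad c_Q\ge N^{-2n-4},\qquad5^n\sum_Qc_Q\le N^3.
\end{equation}

\begin{definition}
Let $H\lesssim1$ be $10n$ times the number of sizes $r$. For $t\in[0,1]^{\mathcal Q}$ set
\[
s_t^r=\frac1N+\frac1H\sum_{r_Q\ge r}t_Qr_Q\eta_Q,\qquad s_t=s_t^{1/N},\qquad\vt_Q(t)=\min\{1,s_t^{r_Q}(y_Q)/r_Q\}.
\]
Let $d_t$ be the length metric on $Y$ with length element $s_t|dx|$. Define an operator $S_t$ and a measure $\vol_t$ on $X$ by
\[
S_t\phi=\sum_Q(1-\vt_Q(t)^2)\lambda_Q(\phi)\eta_Q,\qquad\vol_t=\sum_Qc_Q\vt_Q(t)^2\mathbf 1_{X_Q}.
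\]
\end{definition}

Thus $S_t$ removes the details of $\phi$ below the local scale $s_t$. Each $s_t^r$ is $\frac1{10}$-Lipschitz for $|\cdot|$, and $0\le s_t-s_t^r\le r/10$. Moreover $1/N\le s_t\le N/4$, so that $N^{-2}\le d_t\le N^2/4$ on pairs of distinct points of $X$. Being an infimum of non-decreasing affine functions of $t$, each distance $d_t(x,x')$ is concave and non-decreasing in $t$.

\begin{lemma}\label{conformal}
Let $t,t'\in[0,1]^{\mathcal Q}$.
\begin{enumerate}
\item $\sum c_Q(\vt_Q(t)-\vt_Q(t'))^2\lesssim\sum c_Q(t_Q-t_Q')^2$ and $\vol_t(X)\lesssim1+\sum c_Qt_Q^2$.
\item If $\vt_Q(t)<1$, then $d_t(y_Q,w)\le5r_Q^2$ for all $w\in X_Q$.
\item If $g\ge0$ and $|\phi(x)-\phi(x')|\le d_t(x,x')(g(x)+g(x'))$ for all $x,x'\in X$, then
\[
\int(\lip S_t\phi)^2\,d\mu\lesssim\int g^2\,d\vol_t.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $Q'=(r',y')$ and $r\le r'$,
\[
\sum_{r_Q=r}c_Qr^{-2}\eta_{Q'}(y_Q)\lesssim c_{Q'}/r'^2.
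\]
For $r=r'$ the two sides are equal. For $r<r'$ the left side is $\lesssim(\mu+\upsilon)\{|x-y'|\le3r'\}$, which is at most the right side. By the Cauchy--Schwarz inequality,
\[
(\vt_Q(t)-\vt_Q(t'))^2\lesssim r_Q^{-2}\sum_{r_{Q'}\ge r_Q}r_{Q'}^2\,\eta_{Q'}(y_Q)(t_{Q'}-t'_{Q'})^2.
\]
These two estimates give the first part of (1). The second follows by taking $t'=0$, since $\sum c_Q\vt_Q(0)^2\lesssim m/N^2$.

If $\vt_Q(t)<1$ then $s_t\le2r$ on $\{|x-y|\le2r\}$, which gives (2).

For (3), fix $x\in Y$ and consider only the cells with $|x-y|\le r$. Let $r_0$ be the least size exceeding $s_t(x)/2$, so that $r_0\le s_t(x)$. Since $|s_t^r(y)-s_t(x)|\le r/5$, we have $\vt_Q=1$ if $r<r_0$, and $\vt_Q\ge4/5$ if $r=r_0$. Hence, near $x$,
\[
S_t\phi=\Pi_{r_0}\phi-\phi(0)-\sum_{r_Q\ge r_0}\vt_Q^2\lambda_Q(\phi)\eta_Q.
\]
If $r\ge r_0$ then $d_t(y,w)\le5r^2$ for $w\in X_Q$, and so the oscillation of $\phi$ on $X_Q$ is at most $Cr^2\max_{X_Q}g$. Near $x$, the function $\Pi_{r_0}\phi$ depends only on the values of $\phi$ on $X_Q$, for any one of our cells of size $r_0$. Therefore
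\[
(\lip S_t\phi(x))^2\lesssim\sum_{|x-y_Q|\le r_Q}r_Q^2\vt_Q^2\sum_{w\in X_Q}g(w)^2.
\]
Integrate, using $r^2\mu\{|x-y|\le r\}\le c_Q$.
\end{proof}

\subsection{Choosing the metrics}

We choose $t$ by balancing the cost $\sum c_Qt_Q^2$ against an entropy that measures the size of $d_t$-balls. Set
\[
\varepsilon=1/\#X,\qquad L=\log(1+\#X),\qquad b_l=N^{-2+4l/h}.
\]
Then $L\le(\log m)^2$ and $2L\le b_{l+1}/b_l\lesssim1$. For a probability vector $G$ on $X$ write $\bar G=G+\varepsilon$, which has mass $2$. For $u\in\R^X$ let
\[
E(u)=2+\max_G\Big\{-\langle G,u\rangle-\sum_z\bar G(z)\log\bar G(z)\Big\},
\]
and let $G_u$ be the unique maximising probability vector. The function $E$ is convex, non-increasing and differentiable, with $\nabla E(u)=-G_u$.

\begin{lemma}\label{entropy}
For $u,u'\in\R^X$:
\begin{enumerate}
\item $E(u')-E(u)+\langle G_u,u'-u\rangle\ge\He(\bar G_u,\bar G_{u'})$;
\item $|\log\bar G_u-\log\bar G_{u'}|\le2|u-u'|$;
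\item if $\min u=0$, then $1\le E(u)\le2+2L$, and $G_u(z)=0$ whenever $u(z)\ge L$.
\end{enumerate}
\end{lemma}

\begin{proof}
The left side of (1) is the amount by which $G_u$ fails to attain the maximum for $u'$. By the first order condition at $G_{u'}$, it is at least $\sum\bar G_u\log(\bar G_u/\bar G_{u'})\ge\He(\bar G_u,\bar G_{u'})$.

The first order conditions also give $\bar G_u=\max\{\varepsilon,\alpha_ue^{-u}\}$, where $\alpha_u$ is determined by the mass being $2$. By monotonicity, $|\log\alpha_u-\log\alpha_{u'}|\le|u-u'|$, proving (2). If $\min u=0$ then $\alpha_u\le1+\varepsilon$, which gives the claim about the support of $G_u$. The lower bound for $E$ follows by testing with the unit mass at a zero of $u$, and the upper bound from $\bar G\ge\varepsilon$.
\end{proof}

Call $t=(t_1,\dots,t_k)$ \emph{admissible} if $t_i\in[0,1]^{\mathcal Q}$ and $t_1\ge\dots\ge t_k$. We write $d_i,\vt_{i,Q},S_i,\vol_i$ for the objects associated with $t_i$. For $1\le l\le h$ and $x\in X$, set
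\[
u_{i,l,x}=d_i(x,\cdot)/b_l,\qquad G_{i,l}(x,\cdot)=G_{u_{i,l,x}}.
\]
Thus $G_{i,l}$ is a stochastic matrix. Given $\mu$ and measures $\pi=(\pi_1,\dots,\pi_k)$ on $X$, consider
\[
\mathcal F(t)=\sum_{i,Q}c_Qt_{i,Q}^2+\sum_{i,l,x}\pi_i(x)E(u_{i,l,x})^2.
\]
This is continuous and strictly convex, and so has a unique admissible minimiser $t$. For any admissible $t'$, with associated vectors $u'$,
\begin{equation}\label{first}
\sum_{i,l,x}\pi_i(x)E(u_{i,l,x})\,\langle G_{i,l}(x,\cdot),u'_{i,l,x}-u_{i,l,x}\rangle\le\sum_{i,Q}c_Qt_{i,Q}(t'_{i,Q}-t_{i,Q}).
\end{equation}
Indeed, by concavity, the vectors associated with $t+\alpha(t'-t)$ are at least $u+\alpha(u'-u)$. Substituting the latter can only increase $\mathcal F$, and we differentiate at $\alpha=0$.

We now choose $\pi$ to dominate the measures that it produces. Set $\vt_{0,Q}=1$, $S_0=0$ and $\pi_0=\vol_0=\sum_Qc_Q\mathbf 1_{X_Q}$.

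\begin{proposition}\label{choice}
One can choose $\pi=\pi(\mu)$ such that $\pi$, the minimiser $t$, and the associated $\vt$ and $G$ are Lipschitz functions of $\mu$ with the following properties, for $1\le i\le k$ and $1\le l\le h$.
\begin{enumerate}
\item $\pi_{i-1}\le K\pi_i$, $\ \vol_i\lesssim\pi_i$ and $\pi_i\bar G_{i,l}\lesssim\pi_i$.
\item $\pi_i(X)\le N^3$ and $\pi_k(X)\le2$.
\item Along any motion,
\[
\sum_x\frac{\dot\pi_i(x)^2}{\pi_i(x)}+\sum_Qc_Q\dot\vt_{i,Q}^2+\sum_{x,z}\pi_i(x)\frac{\dot G_{i,l}(x,z)^2}{\bar G_{i,l}(x,z)}\lesssim1.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $t,t'$ be the minimisers for arbitrary data $(\mu,\pi)$ and $(\mu',\pi')$. We suppress indices and use primes for the objects belonging to the second problem. Expanding the squares and applying Lemma \ref{entropy}(1), \eqref{first} and $E\ge1$ gives
\[
\mathcal F(t')-\mathcal F(t)\ge\sum c\,(t'-t)^2+\sum\pi\big[(E'-E)^2+\He(\bar G,\bar G')\big].
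\]
Adding the symmetric inequality,
\begin{align*}
A&:=\sum(c+c')(t'-t)^2+\sum(\pi+\pi')\big[(E'-E)^2+\He(\bar G,\bar G')\big]\\
&\le\sum(c-c')(t'^2-t^2)+\sum(\pi-\pi')(E'^2-E^2).
\end{align*}
We have $|c-c'|\le|\sqrt c-\sqrt{c'}|\sqrt{2(c+c')}$, and likewise for $\pi$. Since $t,t'\le1$ and $E,E'\lesssim1$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{stable}
A\lesssim\He(c,c')+\He(\pi,\pi').
\end{equation}

For $0<\theta<1$ define
\[
\mathcal M_\mu(\pi)_i=\frac{\pi_{i-1}}K+\theta\Big(\vol_i+\sum_{l=1}^h\pi_i\bar G_{i,l}\Big),\qquad1\le i\le k,
\]
where the right side is evaluated at the minimiser for $(\mu,\pi)$. By Lemma \ref{conformal}(1) and the subadditivity of $\He$,
\[
\He(\vol_i,\vol_i')\lesssim\He(c,c')+A,\qquad\He(\pi_i\bar G_{i,l},\pi_i'\bar G'_{i,l})\le4\He(\pi,\pi')+2A.
\]
With \eqref{stable} this gives, for $C$ independent of $\theta$,
\[
\He(\mathcal M_\mu(\pi),\mathcal M_{\mu'}(\pi'))\le(K^{-1}+\theta\Lambda^C)\He(\pi,\pi')+\Lambda^C\He(c,c').
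\]
Take $\theta=\Lambda^{-C'}$ for a sufficiently large absolute constant $C'$, so that the first coefficient is at most $1/2$. Then $\mathcal M_\mu$ is a contraction for the complete metric $\sqrt{\He}$. Let $\pi(\mu)$ be its fixed point. Property (1) is immediate. Moreover $\He(\pi(\mu),\pi(\mu'))\lesssim\He(c,c')\lesssim W_2(\mu,\mu')^2$. Together with \eqref{stable} and Lemma \ref{conformal}(1), this gives (3). It also gives the Lipschitz dependence, as $c$ and $\pi$ are bounded above and away from zero.

For (2), let $M_i=\sum_{j\ge i}\pi_j(X)$. Replacing $t_i,\dots,t_k$ by $0$ preserves admissibility, and so minimality gives $\sum_{j\ge i}\sum_Qc_Qt_{j,Q}^2\lesssim M_i$. By the fixed point equation and Lemma \ref{conformal}(1),
\[
M_i\le(\pi_{i-1}(X)+M_i)/K+\theta\Lambda^C(1+M_i).
\]
For $C'$ large this implies $\pi_i(X)\le M_i\le\frac12N^{-3/k}\pi_{i-1}(X)+\frac12$. Iterate, starting from $\pi_0(X)\le N^3$.
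\end{proof}

\subsection{Constructing the test functions}

From now on, $\pi$ and $t$ are those of Proposition \ref{choice}. Let $G_{i,0}$ be the identity matrix and let $G_{i,h+1}$ have all entries equal to $\varepsilon$. For all $0\le l\le h+1$, we still have $\pi_i\bar G_{i,l}\lesssim\pi_i$, and $G_{i,l}(x,z)=0$ when $d_i(x,z)\ge Lb_l$.

\begin{definition}
For $1\le i\le k$ let $\I_i=\{i\}\times\{0,\dots,h\}\times X$. For $j=(i,l,z)\in\I_i$ set
\begin{gather*}
\psi_j=b_l\,(G_{i,0}G_{i,1}\cdots G_{i,l})(\cdot,z),\qquad\rho_j=\bar G_{i,l}(\cdot,z),\qquad p_j=\pi_i(z),\qquad\Psi_j=S_i\psi_j,\\
\ell_j(\phi)=b_l^{-1}\sum_wG_{i,l+1}(z,w)(\phi(z)-\phi(w)).
\end{gather*}
Let $\I_0=\mathcal Q$, with $p_Q=c_Q$ and $\Psi_Q=r_Q^2\eta_Q$. Let $\I=\I_0\cup\dots\cup\I_k$.
\end{definition}

The $\Psi_j$ are our test functions and the $p_j$ are their weights. For $1\le i\le k$,
\begin{equation}\label{frame}
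\phi-\sum_{j\in\I_i}\ell_j(\phi)\psi_j\ \text{ is constant},\qquad\sum_{j\in\I_i}\rho_j\lesssim1,\qquad\int\rho_j\,d\pi_i\lesssim p_j\quad(j\in\I_i),
\end{equation}
where the first statement holds because the sum over $l$ telescopes.

The next lemma gives pointwise gradient bounds in the sense of Haj{\l}asz \cite{Haj}. We use products of kernels in $\psi_j$ in order to obtain such a bound for $\dot\psi_j$ as well.

\begin{lemma}\label{gradient}
Let $1\le i\le k$. For $j\in\I_i$ and $x,x'\in X$,
\begin{equation}\label{gradA}
|\psi_j(x)-\psi_j(x')|\lesssim d_i(x,x')(\rho_j(x)+\rho_j(x')).
\end{equation}
Along any motion there is a function $J\ge0$ on $X$, with $\int J\,d\pi_i\lesssim1$, such that
\begin{equation}\label{gradB}
\sum_{j\in\I_i}\frac{\dot\rho_j(x)^2}{\rho_j(x)}\le J(x),\qquad\sum_{j\in\I_i}\frac{(\dot\psi_j(x)-\dot\psi_j(x'))^2}{\rho_j(x)+\rho_j(x')}\lesssim d_i(x,x')^2(J(x)+J(x')).
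\end{equation}
\end{lemma}

\begin{proof}
We drop the index $i$ and write $d=d(x,x')$. For $l=0$, \eqref{gradA} holds because distinct points are at distance at least $b_0$, and $\dot\psi_j=\dot\rho_j=0$. For $1\le l\le h$, Lemma \ref{entropy}(2) shows that $\log\bar G_l(\cdot,z)$ is $2/b_l$-Lipschitz. Hence
\begin{equation}\label{kernel}
|G_l(x,z)-G_l(x',z)|\le\frac d{b_l}(\bar G_l(x,z)+\bar G_l(x',z)),\qquad\sum_z|G_l(x,z)-G_l(x',z)|\le\frac{4d}{b_l}.
\end{equation}
Let $P_{a,l}=G_a\cdots G_l$. We claim that, for $1\le a\le l$,
\begin{equation}\label{product}
|P_{a,l}(x,z)-P_{a,l}(x',z)|\le(CL)^{l-a}\frac d{b_l}(\bar G_l(x,z)+\bar G_l(x',z)).
\end{equation}
The case $a=l$ is \eqref{kernel}. For $a<l$, the difference on the left equals
\[
\sum_w(G_a(x,w)-G_a(x',w))(P_{a+1,l}(w,z)-P_{a+1,l}(x,z)).
\]
Each contributing $w$ is within $Lb_a\le b_l$ of $x$ or $x'$. So $d(w,x)\le d+Lb_a$ and
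\begin{equation}\label{near}
\bar G_l(w,z)\le e^2(\bar G_l(x,z)+\bar G_l(x',z)).
\end{equation}
As $\min\{2,4d/b_a\}(d+Lb_a)\le(2+4L)d$, the claim follows by downward induction on $a$. Since $(CL)^h\lesssim1$, this proves \eqref{gradA}.

Now set
\[
I(w)=\sum_{a=1}^h\sum_v\frac{\dot G_a(w,v)^2}{\bar G_a(w,v)},\qquad J=\sum_{a=0}^h\bar G_aI\ge I.
\]
Then $\int J\,d\pi\lesssim\int I\,d\pi\lesssim1$ by Proposition \ref{choice}, and the first part of \eqref{gradB} holds.

Fix $l\ge1$. Let $f_l=\dot G_l$ and $f_a=\dot G_aP_{a+1,l}$ for $1\le a<l$. The vector $\dot G_a(w,\cdot)$ has sum zero and $\ell_1$ norm at most $\sqrt{2I(w)}$. It vanishes wherever $G_a(w,\cdot)$ does, since $G_a\ge0$. So \eqref{product} gives $|f_a(w,z)|\lesssim(b_a/b_l)\sqrt{I(w)}\,\bar G_l(w,z)$ for $a<l$. Thus, for every $a\le l$,
\[
\sum_z\frac{f_a(w,z)^2}{\bar G_l(w,z)}\lesssim\frac{b_a^2}{b_l^2}I(w).
\]
By the product rule, for $j=(i,l,z)$,
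\[
\dot\psi_j(x)-\dot\psi_j(x')=b_l\sum_{a=1}^l\sum_w(P_{0,a-1}(x,w)-P_{0,a-1}(x',w))f_a(w,z).
\]
Each contributing $w$ is within $2Lb_{a-1}\le b_l$ of $x$ or $x'$, so that \eqref{near} holds. Minkowski's inequality and \eqref{gradA} now give
\[
\Big(\sum_z\frac{(\dot\psi_j(x)-\dot\psi_j(x'))^2}{\rho_j(x)+\rho_j(x')}\Big)^{1/2}\lesssim d\sum_{a=1}^l\frac{b_a}{b_{a-1}}\sum_w(\bar G_{a-1}(x,w)+\bar G_{a-1}(x',w))\sqrt{I(w)}.
\]
The right side is $\lesssim d\sqrt{J(x)+J(x')}$. Square and sum over $l$.
\end{proof}

We deduce that the linear relations between the stages vary slowly.

\begin{proposition}\label{transfer}
For $1\le i\le k$, $j\in\I_i$ and $q\in\I_0\cup\I_{i-1}$, there are Lipschitz functions $T_{qj}$ and $V_{qj}>0$ of $\mu$ such that
\[
\Psi_j=\sum_qT_{qj}\Psi_q,\qquad|T_{qj}|\le V_{qj},\qquad\sum_jV_{qj}\lesssim1.
\]
Along any motion, $\sum_{q,j}p_q(\dot T_{qj}^2+\dot V_{qj}^2)/V_{qj}\lesssim K$.
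\end{proposition}

\begin{proof}
As $k\lesssim1$, we may fix $i$. Write $\Psi_j=(S_i-S_{i-1})\psi_j+S_{i-1}\psi_j$. If $i\ge2$, expand $\psi_j$ in the last term using \eqref{frame} at stage $i-1$, noting that $S_{i-1}$ annihilates constants. This gives the required expansion, with coefficients of the form
\[
T_{qj}=b^{-1}\sum_w\gamma(w)(\psi_j(y)-\psi_j(w)).
\]
Here $y$, $b$, $\gamma$ and a majorant $\bar\gamma\ge\gamma\ge0$ depend on $q$ as follows:
\[
\begin{array}{llll}
q=Q=(r,y):&b=r^2,&\gamma=(\vt_{i-1,Q}^2-\vt_{i,Q}^2)e_Q,&\bar\gamma=\vt_{i-1,Q}^2e_Q;\\[3pt]
q=(i-1,l,y):&b=b_l,&\gamma=G_{i-1,l+1}(y,\cdot),&\bar\gamma=\bar G_{i-1,l+1}(y,\cdot).
\end{array}
\]
Sums over $w$ range over the support of $\bar\gamma$, which does not depend on $\mu$, and $\sum_w\bar\gamma(w)\le2$.

If $\gamma(w)>0$, and in particular if $\dot\gamma(w)\ne0$, then $d_i(y,w)\lesssim b$. In the first case this is Lemma \ref{conformal}(2), and in the second it follows from $d_i\le d_{i-1}$. Proposition \ref{choice} and $\vt_i\le\vt_{i-1}$ give
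\begin{equation}\label{gamma}
\sum_{q,w}p_q\frac{\dot\gamma(w)^2+\dot{\bar\gamma}(w)^2}{\bar\gamma(w)}\lesssim1,\qquad\sum_{q,w}p_q\bar\gamma(w)(\dir y+\dir w)\lesssim\pi_{i-1}\le K\pi_i.
\end{equation}

Define $V_{qj}=\Lambda^C\sum_w\bar\gamma(w)(\rho_j(y)+\rho_j(w))$, with $C$ large enough that \eqref{gradA} gives $|T_{qj}|\le V_{qj}$. Then $\sum_jV_{qj}\lesssim1$ by \eqref{frame}. Differentiate $T_{qj}$ and $V_{qj}$ by the product rule, and apply the inequality $(\sum\alpha_w)^2/\sum\beta_w\le\sum\alpha_w^2/\beta_w$. By Lemma \ref{gradient} we obtain
\[
\sum_j\frac{\dot T_{qj}^2+\dot V_{qj}^2}{V_{qj}}\lesssim\sum_w\Big[\frac{\dot\gamma(w)^2+\dot{\bar\gamma}(w)^2}{\bar\gamma(w)}+\bar\gamma(w)(J(y)+J(w))\Big].
\]
Multiply by $p_q$, sum over $q$ and use \eqref{gamma}.
\end{proof}

\subsection{The test functions estimate \texorpdfstring{$W_2$}{W2}}

We first bound the rate at which the integrals of the test functions change, when the functions are held fixed.

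\begin{lemma}\label{upper}
Along a motion, let $\Psi_j$ and $p_j$ be those of $\mu_\tau$, and let $\xi_j=\frac d{d\alpha}\big|_{\alpha=0}\int\Psi_j\,d\mu_{\tau+\alpha}$. Then $\sum_{j\in\I}\xi_j^2/p_j\lesssim1$.
\end{lemma}

\begin{proof}
The derivatives exist for almost every $\tau$, since each $\Psi_j$ is a linear combination of the $\eta_Q$. The Cauchy--Schwarz inequality gives $\xi_Q^2\le n^2c_Q\sum_{|x_a-y|\le r}|v_a|^2$, which deals with $\I_0$.

Let $i\ge1$ and $\phi=\sum_{j\in\I_i}\beta_j\psi_j$, where $\sum\beta_j^2p_j\le1$. By \eqref{gradA}, the hypothesis of Lemma \ref{conformal}(3) holds with $g=\Lambda^C\sum|\beta_j|\rho_j$. By \eqref{frame}, $\int g^2\,d\pi_i\lesssim\sum\beta_j^2\int\rho_j\,d\pi_i\lesssim1$. Since $\vol_i\lesssim\pi_i$,
\[
\Big(\sum_j\beta_j\xi_j\Big)^2\le\int(\lip S_i\phi)^2\,d\mu_\tau\lesssim1.
\]
Take the supremum over $\beta$ and sum over $i$.
\end{proof}

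For the lower bound, we decompose a Kantorovich potential by Lipschitz truncation with respect to each $d_i$. For a complex number $z$, write
\[
[z]_j=\min\{|z|,|z|^2/p_j\}.
\]

\begin{proposition}\label{lower}
Let $\Psi_j$ and $p_j$ be those of $\mu$, and let $\xi_j=\int\Psi_j\,d(\mu-\nu)$. Then
\[
W_2(\mu,\nu)\lesssim K+\He(c(\mu),c(\nu))+\sum_{j\in\I}[\xi_j]_j.
\]
\end{proposition}

\begin{proof}
We may assume that $\Delta=W_2(\mu,\nu)\ge1$. Label $\mu=\sum\dir{x_a}$ and $\nu=\sum\dir{x_a'}$ optimally. By linear programming duality there are numbers $\alpha_a,\beta_b$ with $\alpha_a+\beta_b\le\|x_a-x_b'\|^2$, with equality when $a=b$. On $Y$ set
\[
\phi(x)=\Delta^{-1}\min_b(2\|x-x_b'\|^2-\beta_b),\qquad\sigma(x)=\Delta^{-1}\min_a(|x-x_a|+|x_a-x_a'|).
\]
Then $\phi(x_a)\ge\alpha_a/\Delta$ and $\phi(x_a')\le-\beta_a/\Delta$, so that
\begin{equation}\label{dual}
\int\phi\,d(\mu-\nu)\ge\Delta.
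\end{equation}
If $b$ attains the minimum at $x$, then for every $a$,
\[
2\|x-x_b'\|^2-2\|x-x_a'\|^2\le\beta_b-\beta_a\le\|x_a-x_b'\|^2\le\tfrac32\|x-x_b'\|^2+3\|x-x_a\|^2.
\]
Hence $\lip\phi\lesssim\sigma$. Also, $\sigma$ is $1$-Lipschitz, $\sigma\le2N$, and $\int\sigma^2\,d(\mu+\nu+\upsilon)\le9$.

Let $t_Q^*=1$ if $8r\le\sigma(y)$, and $t_Q^*=0$ otherwise. If $t_Q^*=1$ then $\sigma\ge4r$ on $\{|x-y|\le4r\}$, and so $\sum c_Qt_Q^*\lesssim1$. If a size $r$ satisfies $9r\le\sigma(x)$, then $s_{t^*}(x)\ge r/H$. Therefore $\sigma\lesssim s_{t^*}$.

The sequence $t_i'=\max\{t_i,t^*\}$ is admissible. Its metrics satisfy $d_i'\ge d_i$ and $|\phi(x)-\phi(x')|\lesssim d_i'(x,x')$. Let $Z_i$ be the set of $x\in X$ such that
\[
\sum_zG_{i,l}(x,z)(d_i'(x,z)-d_i(x,z))>b_l\quad\text{for some }1\le l\le h.
\]
The right side of \eqref{first} is at most $k\sum c_Qt_Q^*$, and the terms on its left are non-negative. Hence
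\begin{equation}\label{bad}
\pi_i(Z_i)\lesssim1.
\end{equation}

Given distinct $x,x'\in X\setminus Z_i$, take the least $l\ge1$ with $b_l\ge4d_i(x,x')$. Then $l\le h$. By \eqref{kernel}, the minimum of $G_{i,l}(x,\cdot)$ and $G_{i,l}(x',\cdot)$ has mass at least $1/2$. Integrating $d_i'(x,x')\le d_i'(x,z)+d_i'(x',z)$ against it gives
\[
d_i'(x,x')\le4(L+1)b_l\lesssim d_i(x,x').
\]
By McShane's extension theorem, there is a function $\phi_i$ on $X$ that agrees with $\phi$ outside $Z_i$ and has $d_i$-Lipschitz constant $\lesssim1$. With $\phi_{k+1}=0$, summation by parts gives
\begin{equation}\label{decomp}
\phi=\phi(0)+(\phi-\Pi_{1/N}\phi)+R+\sum_{i=1}^kS_i(\phi_i-\phi_{i+1}),
\end{equation}
where
\[
R=\sum_Q\Big[\vt_{k,Q}^2\lambda_Q(\phi)+\sum_{i=1}^k(\vt_{i-1,Q}^2-\vt_{i,Q}^2)\lambda_Q(\phi-\phi_i)\Big]\eta_Q.
\]
We integrate each term against $\mu-\nu$. The constant contributes nothing. The second term is $\lesssim\sigma^2+N^{-2}$ in absolute value, and contributes $\lesssim1$.

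To estimate $R$, let
\[
\zeta_Q=\vt_{k,Q}^2+\sum_{i:\,X_Q\cap Z_i\ne\emptyset}(\vt_{i-1,Q}^2-\vt_{i,Q}^2)\le1.
\]
By Proposition \ref{choice} and \eqref{bad}, $\sum c_Q\zeta_Q\le\vol_k(X)+\sum_i\vol_{i-1}(Z_i)\lesssim K$. On the support of $\eta_Q$ we have $|\lambda_Q(\phi)|\lesssim r(\sigma+r)$. If $\vt_{i,Q}<1$, then $|\lambda_Q(\phi_i)|\lesssim r^2$ by Lemma \ref{conformal}(2). Therefore $|R|\lesssim\sigma^2+\sum\zeta_Qr_Q^2\eta_Q$, and
\[
\int|R|\,d(\mu+\nu)\lesssim1+\sum_Q\zeta_Q(c_Q(\mu)+c_Q(\nu))\lesssim K+\He(c(\mu),c(\nu)).
\]

Finally, $f=\phi_i-\phi_{i+1}$ has $d_i$-Lipschitz constant $\lesssim1$, as $d_{i+1}\le d_i$. It vanishes outside a set $Z$ with $\pi_i(Z)\lesssim K$: take $Z=Z_i\cup Z_{i+1}$ if $i<k$, and $Z=X$ if $i=k$. For $j=(i,l,z)$,
\[
|\ell_j(f)|\lesssim\mathbf 1_Z(z)+(G_{i,l+1}\mathbf 1_Z)(z).
\]
Thus $|\ell_j(f)|\lesssim1$ and $\sum_{j\in\I_i}p_j|\ell_j(f)|\lesssim K$. Using \eqref{frame} and $|\xi_j|\le p_j+[\xi_j]_j$,
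\[
\Big|\int S_if\,d(\mu-\nu)\Big|=\Big|\sum_{j\in\I_i}\ell_j(f)\xi_j\Big|\lesssim K+\sum_{j\in\I_i}[\xi_j]_j.
\]
The result follows from \eqref{dual} and \eqref{decomp}.
\end{proof}

\section{From adapted coordinates to Hilbert space}\label{sec-hilbert}

The numbers $\xi_j$ in Proposition \ref{lower} are not increments of a function on $\A(Y)$, because $\Psi_j$ depends on $\mu$. We now approximate them by phases of inner products.

Let $\mathcal D$ be the set of powers of two in $[e^{-(\log m)^2},N^5]$, so that $\#\mathcal D\lesssim1$. By \eqref{c} and Proposition \ref{choice}, $K^{-k}N^{-2n-4}\le p_j\le N^3$. Hence $\omega_a(p_j)=0$ for $a\notin\mathcal D$. For a vector $U$, write $U^+=U$, and write $U^-$ for its complex conjugate in a fixed orthonormal basis.

\begin{definition}
We define unit vectors $U_{j,a}(\mu)$, for $j\in\I$ and $a\in\mathcal D$, by induction on the stage. For $Q\in\I_0$ let $U_{Q,a}=\exp(\frac{\mathrm i}a\int\Psi_Q\,d\mu)$. For $j\in\I_i$ with $i\ge1$, and $q\in\I_0\cup\I_{i-1}$, let
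\[
w_j^{q,a,\pm}=\omega_a(p_q)\sqrt{V_{qj}\pm T_{qj}/2},\qquad B_j=\bigoplus_{q,a,\pm}w_j^{q,a,\pm}U_{q,a}^\pm,\qquad U_{j,a}=\Coh(B_j/\sqrt a).
\]
With $w_j=B_j=0$ for $j\in\I_0$, define
\[
F(\mu)=\Big(\sqrt{p_j},\ w_j,\ B_j,\ \big((\sqrt a-\sqrt{p_j})_+U_{j,a}\big)_{a\in\mathcal D}\Big)_{j\in\I}.
\]
\end{definition}

The map $F$ is Lipschitz, being built from finitely many Lipschitz maps. To estimate it, consider two tuples $\mu,\nu$ and use primes for the objects belonging to $\nu$. By \eqref{coh}, $\langle U_{j,a},U_{j,a}'\rangle=e^{\kappa_j/a}$, where
\[
\kappa_Q=\mathrm i\int\Psi_Q\,d(\mu-\nu),\qquad\kappa_j=-\tfrac12\|B_j-B_j'\|^2+\mathrm i\im\langle B_j,B_j'\rangle\quad(j\notin\I_0).
\]
For $j\notin\I_0$, abbreviating $w=w_j^{q,a,\pm}$, this gives
\begin{align}
\im\kappa_j&=\sum_{q,a,\pm}\pm ww'\im e^{\kappa_q/a},\label{imk}\\
-\re\kappa_j&=\tfrac12\|w_j-w_j'\|^2+\sum_{q,a,\pm}ww'\re(1-e^{\kappa_q/a}).\label{rek}
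\end{align}
By \eqref{omega}, the weights satisfy
\begin{equation}\label{moments}
\sum_{a,\pm}\pm\frac{w^2}a=T_{qj},\qquad\sum_{a,\pm}\frac{w^2}a=2V_{qj},
\end{equation}
and $w=0$ unless $p_q/2<a<2p_q$. In particular $\|B_j\|^2\lesssim N^3$, and so $|\kappa_j|\le N^4$ for all $j$.

\begin{lemma}\label{F-up}
$F$ is $D^C$-Lipschitz.
\end{lemma}

\begin{proof}
Consider a motion, at a time $\tau$ at which all of the $p_j$, $w_j$ and $\int\Psi_Q\,d\mu_\tau$ are differentiable and the estimates of Section \ref{sec-coord} hold. By \eqref{c} and Proposition \ref{choice}, $\sum_j\dot p_j^2/p_j\lesssim1$. By \eqref{omega} and Proposition \ref{transfer},
\[
\sum_j\|\dot w_j\|^2\le C\sum_{q,j}\Big[V_{qj}\frac{\dot p_q^2}{p_q}+p_q\frac{\dot T_{qj}^2+\dot V_{qj}^2}{V_{qj}}\Big]\lesssim K.
\]
Form $\kappa_j$ for the pair $(\mu_{\tau+\alpha},\mu_\tau)$, and let $A_j=\limsup_{\alpha\to0}|\re\kappa_j|/\alpha^2$. This is finite since $B_j$ is Lipschitz, and vanishes for $j\in\I_0$. Let $\xi_j$ be as in Lemma \ref{upper}, so that $\xi_j=\sum_qT_{qj}\xi_q$. By \eqref{imk}, \eqref{moments} and induction, $\kappa_j=\mathrm i\alpha\xi_j+o(\alpha)$.

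For $\re z\le0$ we have $\re(1-e^z)\le|\re z|+\frac12(\im z)^2$. Hence \eqref{rek} and \eqref{moments} give
\[
A_j\le\tfrac12\|\dot w_j\|^2+2\sum_qV_{qj}(A_q+\xi_q^2/p_q).
\]
Summing, and using Lemma \ref{upper}, $\sum_{\I_i}A_j\le\Lambda^C(K+\sum_{\I_{i-1}}A_q)$. After $k$ steps we obtain $\sum_{\I}A_j\le\Lambda^{Ck}K\le D^C$.

This bounds the speed of the first three components of $F$. In the last component, the entry with index $(j,a)$ has squared speed at most
\[
\dot p_j^2/p_j+(\sqrt a-\sqrt{p_j})_+^2\big(2A_j/a+\xi_j^2/a^2\big)\le\dot p_j^2/p_j+2A_j+\xi_j^2/p_j.
\]
Summing over $j$ and $a$ completes the proof.
\end{proof}

\begin{lemma}\label{F-low}
For all $\mu,\nu\in\A(Y)$, we have $W_2(\mu,\nu)\le D^C(1+\|F(\mu)-F(\nu)\|^2)$.
\end{lemma}

\begin{proof}
Write $M=\|F(\mu)-F(\nu)\|^2$. For each $j$, take the least $a\in\mathcal D$ with $a\ge\max\{4p_j,|\kappa_j|\}$. Since $|1-e^z|\ge|z|/4$ for $|z|\le1$, applying \eqref{unit} to the entry with index $(j,a)$ shows that it contributes at least $|\kappa_j|^2/(Ca)$ to $M$. Therefore
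\begin{equation}\label{kappa}
\sum_j[\kappa_j]_j\le CM.
\end{equation}

Let $\xi_j$ be as in Proposition \ref{lower} and set $\epsilon_j=|\im\kappa_j-\xi_j|$, which vanishes for $j\in\I_0$. For $\re z\le0$, both $(\im e^z)^2$ and $|\im(e^z-z)|$ are at most $C\min\{|z|,|z|^2\}$. Consequently
\[
|ww'\im e^z-w^2\im z|\le(w-w')^2+Cw^2\min\{|z|,|z|^2\}.
\]
Apply this to \eqref{imk} with $z=\kappa_q/a$. By \eqref{moments} and $\xi_j=\sum_qT_{qj}\xi_q$,
\[
\epsilon_j\le\|w_j-w_j'\|^2+\sum_qV_{qj}(\epsilon_q+C[\kappa_q]_q).
\]
With \eqref{kappa}, this gives $\sum_{\I_i}\epsilon_j\le\Lambda^C(M+\sum_{\I_{i-1}}\epsilon_q)$, and so $\sum_\I\epsilon_j\le D^CM$.

The function $[z]_j$ is non-decreasing and $2$-Lipschitz in $|z|$. Hence $\sum_j[\xi_j]_j\le\sum_j([\kappa_j]_j+2\epsilon_j)\le D^CM$. Since also $\He(c(\mu),c(\nu))\le M$, the result follows from Proposition \ref{lower}.
\end{proof}

We can now assemble the embedding.

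\begin{theorem}\label{embed}
$\A(\R^k)$ embeds into Hilbert space with distortion at most $D^C$.
\end{theorem}

\begin{proof}
By Lemmas \ref{F-up} and \ref{F-low}, there is $1\le D_0\le D^C$ such that $F$ is $D_0$-Lipschitz, and $\|F(\mu)-F(\nu)\|\ge1$ whenever $W_2(\mu,\nu)\ge D_0$.

For each power of two $a\in[1/m,N/2]$, map $[-1,1]^{2k}$ into $Y$ by a translation and a dilation by $a$, and then apply $F/a$. This gives $C\log m$ maps on $\A([-1,1]^{2k})$, each $D_0$-Lipschitz. If two tuples are at distance $\Delta\ge m^{-10}$, then one of these $a$ lies in $[D_0/\Delta,2D_0/\Delta)$, and the corresponding map separates them by at least $\Delta/(2D_0)$. Take the direct sum, normalise and rescale. For each cell $Q=(r,y)$ of Section \ref{sec-cubes}, we obtain a $1$-Lipschitz map $F_Q$ from $\A([-mr,mr]^{2k})$ to Hilbert space with
\[
W_2(\mu,\nu)\le D^C\|F_Q(\mu)-F_Q(\nu)\|+m^{-9}r.
\]
We may assume that $F_Q(m\dir0)=0$.

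For $\mu\in\A(\R^k)$ define
\[
\zeta(\mu)=\big(\Sigma\mu,\ (F_Q(\Phi_Q\mu))_Q\big).
\]
Since $\Phi_Q(m\dir0)=m\dir0$, Lemma \ref{glue-up} shows that $\zeta$ takes values in the $\ell_2$-sum and is $\Lambda^C$-Lipschitz. If $\Delta=W_2(\mu,\nu)$, then Lemma \ref{glue-low} gives
\[
\Delta^2\le D^C\|\zeta(\mu)-\zeta(\nu)\|^2+Cm(m^{-3}\Delta)^2.
\]
The last term is at most $\Delta^2/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{embed}, Lemma \ref{proj} and $m^{1/k}\le D$, the space $\A(\ell_2)$ embeds into Hilbert space with distortion at most $D^C$. We have $\log D\le C(\log m)^{3/4}(\log\log m)^{1/4}$. By Lemmas \ref{bgp} and \ref{short}, $(\B(\Omega),Wb_2)$ embeds into $\mathcal A_{2m}(\ell_2)$ with distortion at most $C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{allp}]
By Lemma \ref{bgp} and H\"older's inequality, the identity map between $Wb_p$ and $Wb_2$ on $\B(\Omega)$ has distortion at most $(2m)^{|1/p-1/2|}$. The upper bound follows from Theorem \ref{main}.

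For the lower bound, fix distinct $x_1,\dots,x_m\in\Omega$ and a unit vector $e$. The map $u\mapsto\sum_i\dir{x_i+u_ie}$ is isometric on a neighbourhood of $0$ in $\ell_p^m$. Compose it with an embedding into Hilbert space of distortion $A$, and differentiate at a point given by Rademacher's theorem. This produces a linear map $T\colon\ell_p^m\to\ell_2$ of distortion at most $A$. For the standard basis $(e_i)$, the average of $\|\sum\pm Te_i\|^2$ over all signs equals $\sum\|Te_i\|^2$, which forces $A\ge m^{|1/p-1/2|}$.
\end{proof}

\begin{remark}\label{final}
For $\Omega\subset\R^n$ with $n\ge3$, the least distortion of $(\B(\Omega),Wb_2)$ tends to infinity with $m$. This is deduced in \cite[Remark 5.3]{BGP} from the work of Andoni, Naor and Neiman \cite{ANN}. The bound in Theorem \ref{main} therefore cannot be replaced by a constant. We do not know whether it can be replaced by a power of $\log m$. Note also that, unlike the embeddings of $\A(\R^n)$ in \cite{Alm,DWTLB}, ours has an infinite dimensional target.
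\end{remark}

\end{document}
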